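\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\dd}{\mathbf d}
\newcommand{\ee}{\mathbf e}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Local extensions of nonlocal operators with variable kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

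\begin{abstract}
Take a symmetric kernel $K(x,y)$ on $\R^d$, comparable to $|x-y|^{-d-2s}$. It may be anisotropic, and it may vary with the point and with the scale. We prove that if $K$ satisfies scale invariant Gevrey estimates off the diagonal, then the associated nonlocal operator is exactly the Dirichlet-to-Neumann map of a degenerate elliptic operator on $\R^n\setminus\R^d$, for some finite $n$. The coefficient is a power of the distance to $\R^d$ times a real, bounded, uniformly elliptic matrix, which need not be symmetric. The Gevrey scale is optimal: any larger Denjoy--Carleman class contains a kernel that has no such extension in any dimension. This determines the smoothness classes for which the Caffarelli--Silvestre extension problem is solvable with finitely many extra variables.
\end{abstract}

\maketitle

\noindent{\bf Key words:} Caffarelli--Silvestre extension, Dirichlet-to-Neumann map, degenerate elliptic operators, higher codimension, resistor networks, Gevrey classes.

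\noindent AMS classification: 35R11, 35J70, 35R30, 31C25.

\tableofcontents

\section{Motivation and an overview of the results}

\subsection{Motivation}
Much of the theory of the fractional Laplacian rests on the theorem of Caffarelli and Silvestre \cite{CS} that $(-\Delta)^s$ is the Dirichlet-to-Neumann map of $-\dv t^{1-2s}\nabla$ in a half-space. In Section 7 of their paper, they point out that equations with variable coefficients, possibly only measurable and singular at the boundary, produce other integro-differential operators. They expect that many operators arise in this way but that not all do, and they leave open the question of which ones. For coefficients that depend on the boundary variable, the question is again recorded as open in \cite[Section 1]{Kw}.

The basic operators to test are those given by the forms
\begin{equation}\label{QK}
\cQ_K(f,g)=\frac12\iint_{\R^d\times\R^d}K(x,y)\,(f(x)-f(y))\,(g(x)-g(y))\,dx\,dy,
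\end{equation}
where $K$ is comparable to $|x-y|^{-d-2s}$ and $0<s<1$. A single extra variable leaves little room. When $d=1$, for instance, planarity imposes sign conditions on determinants formed from $K$ \cite{IM}. But the point of an extension is that it is local and elliptic, so it is natural to allow any finite number of extra variables. We show that the question then has a sharp answer in terms of the smoothness of $K$.

\subsection{Some history}
The probabilistic form of the extension goes back to Molchanov and Ostrovskii \cite{MO}. Exact extensions are known for fractional powers of second order operators (Stinga and Torrea \cite{ST}), for complete Bernstein functions of the Laplacian (Kwa\'snicki and Mucha \cite{KM}), and for L\'evy operators on the line with completely monotone kernels (Kwa\'snicki \cite{Kw}). In each case a spectral decomposition reduces the problem to an ordinary differential equation.

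For variable kernels, the results we know are of three other kinds. Guillen, Kitagawa and Schwab \cite{GKS} start from the local equation and estimate the kernel of its Dirichlet-to-Neumann map. Capogna, Kline, Korte, Shanmugalingam and Snipes \cite{CKKSS} build, on any compact doubling space, an extension whose boundary form is comparable to the Besov energy. Camar-Eddine and Seppecher \cite{CES} obtain very general nonlocal forms as limits of conductivities whose contrast tends to infinity. None of these produces a prescribed kernel exactly from a uniformly elliptic equation.

\subsection{An outline of the results and of the proof}
For $n\ge d+2$ set $\Omega=\R^n\setminus\R^d$ and $w(X)=\dist(X,\R^d)^{d+2-2s-n}$. A matrix $A$ is called \emph{elliptic} if it is real, measurable and bounded, and $A\xi\cdot\xi\ge c|\xi|^2$ for some $c>0$. We do not require symmetry. The operators $-\dv wA\nabla$ belong to the class studied by David, Feneuil and Mayboroda \cite{DFM}. If $u_f$ is the finite energy solution with trace $f$, and $G$ is any finite energy function with trace $g$, the Dirichlet-to-Neumann form is
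\[
\cD_A(f,g)=\int_\Omega A\nabla u_f\cdot\nabla G\;w\,dX.
\]
We say that $K$ \emph{has an extension in $\R^n$} if $\cQ_K=\cD_A$ for some elliptic $A$.

Given a sequence $M=(M_j)_{j\ge0}$, a \emph{kernel of class $M$} is a function, smooth off the diagonal, such that for some constant $C_0$
\begin{enumerate}
\item[(H1)] $K(x,y)=K(y,x)\ge C_0^{-1}|x-y|^{-d-2s}$;
\item[(H2)] $|\partial_{x,y}^\alpha K(x,y)|\le C_0^{|\alpha|+1}M_{|\alpha|}\,|x-y|^{-d-2s-|\alpha|}$ for every multi-index $\alpha$.
\end{enumerate}
It is a \emph{Gevrey kernel} if this holds with $M_j=j!^\gamma$ for some finite $\gamma$.

\begin{theorem}\label{Main1}
Let $d\ge1$ and $0<s<1$. Every Gevrey kernel has an extension in $\R^n$ for some $n$.
\end{theorem}

\begin{theorem}\label{Main2}
Let $M$ be log-convex, with $M_0=1$ and $M_j\ge j!^2$. There is a translation invariant kernel of class $M$ that can have an extension in $\R^n$ only if $M_j\le C^jj!^n$ for some $C$ and all $j$.
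\end{theorem}

\begin{corollary}
Let $M$ be as in Theorem \ref{Main2}. Every kernel of class $M$ has an extension in some dimension if and only if $M_j\le C^jj!^\gamma$ for some $C$ and $\gamma$. In particular, some $C^\infty$ kernels have no extension at all, and no single $n$ works for all Gevrey orders.
\end{corollary}

Let us be precise about the scope. The matrix of Theorem \ref{Main1} is not symmetric and depends on $x$, even when $K$ is translation invariant, and $n$ depends on $K$. Our criterion concerns classes of kernels. We do not describe all the individual kernels that have an extension, nor those that have one in a given dimension.

The proof of Theorem \ref{Main1} has two independent halves. In Section \ref{Snet} we show that $\cQ_K$ is exactly the boundary form of a resistor network in the hyperbolic half-space, whose conductances decay doubly exponentially. This is the only place where the Gevrey condition is used. We then show that every such network is realized exactly by an elliptic matrix (Proposition \ref{Preal}). A conductivity of high but finite contrast realizes it up to small errors (Section \ref{Sapp}). The errors are nonlocal, and we cancel them with compactly supported solutions that oscillate in extra variables. Each of these carries one number from the place where it can be read to the place where it is needed (Sections \ref{Scar} and \ref{Smat}). Theorem \ref{Main2} is proved in Section \ref{Sneg}.

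Several ingredients are borrowed. Thin conducting fibers are used to create nonlocal interactions in \cite{CES}. The basis of Lemma \ref{Lbasis} is built as in the localized orthogonal decomposition of \cite{MP,HP}. Lemma \ref{Lwall} is a version of the frequency cascades of Pli\'s \cite{Pl}, Miller \cite{Mi} and Filonov \cite{Fi}. Lemma \ref{Lrank} follows the low rank argument of Bebendorf and Hackbusch \cite{BH}.

\section{The setting, and some examples}\label{Sset}

Let $W$ be the space of functions on $\Omega$ with $\int|\nabla u|^2w<\infty$, and let $H$ be the homogeneous space $\dot H^s(\R^d)$, in which $C_0^\infty(\R^d)$ is dense. We use the following facts from \cite[Sections 6, 8, 9, 11, 12]{DFM}.

There is a bounded trace from $W$ to $H$, given by nontangential limits of averages, and it has a bounded right inverse. Its kernel $W_0$ is the completion of $C_0^\infty(\Omega)$. For elliptic $A$ and $f\in H$ there is a unique solution $u_f\in W$ with trace $f$, and $\|u_f\|_W\le C\|f\|_H$. Hence $\cD_A$ is well defined and bounded on $H\times H$. The Caccioppoli inequality holds up to the boundary wherever the trace vanishes.

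Moreover $w$ is an $A_2$ weight on $\R^n$ and $\R^d$ has codimension at least two. So functions of $W$ satisfy the weighted Poincar\'e inequality on all cubes of $\R^n$ \cite{FKS}. For $A=I$ the solutions are radial in the last $n-d$ variables and solve the equation of \cite{CS}. Thus $|x-y|^{-d-2s}$ has an extension in every $\R^n$, with $A$ a multiple of $I$.

Here are some Gevrey kernels, written as $K=\kappa(x,y)|x-y|^{-d-2s}$. One can take for $\kappa$ any positive even Gevrey function of $(x-y)/|x-y|$, which gives anisotropic stable operators. One can take any positive symmetric Gevrey function equal to $1$ outside a compact set. One can also take a Gevrey Whitney partition of unity $(\varphi_i)$ of the complement of the diagonal, pick arbitrary numbers $\kappa_i\in[1,100]$, and symmetrize $\sum\kappa_i\varphi_i$. In the last example $\kappa$ need not have a limit on the diagonal.

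\section{A network with a prescribed boundary form}\label{Snet}

Let $\HH=\R^d\times(0,\infty)$, with the metric $t^{-2}(dx^2+dt^2)$ and the distance $\dd$. Given an integer $B\ge2$, set
\[
\ell_k=B^{-k},\qquad V_k=\ell_k\mathbb Z^d\times\{\ell_k\},\qquad V=\bigcup_{k\in\mathbb Z}V_k,\qquad \pi_p=\ell_k^{d-2s}\ \text{ for }p\in V_k.
\]
Two vertices are \emph{neighbors} if they are adjacent in some lattice $V_k$, or if they are of the form $(x,\ell_k)$ and $(x,\ell_{k+1})$. A \emph{network} is a family of conductances $c_{pq}=c_{qp}\ge0$, $p\ne q$, such that for some $C,\beta>0$
\begin{enumerate}
\item[(N1)] $c_{pq}\le C\pi_p\exp(-e^{\beta\dd(p,q)})$ for all $p,q$;
\item[(N2)] $c_{pq}\ge C^{-1}\pi_p$ when $p$ and $q$ are neighbors.
\end{enumerate}
Its energy is $\cN(u,u')=\frac12\sum c_{pq}(u_p-u_q)(u'_p-u'_q)$. A function $u$ of finite energy is \emph{harmonic} if $\cN(u,u')=0$ for all finitely supported $u'$. It \emph{has boundary values} $f$ if $u(x,\ell_k)-f(x)\to0$, uniformly in $x$, as $k\to+\infty$.

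\begin{proposition}\label{Pnet}
For every Gevrey kernel $K$ there is a network with the following property. For $f,g\in C_0^\infty(\R^d)$ there are functions $u,u'$ of finite energy, with boundary values $f,g$, such that $u$ is harmonic and $\cN(u,u')=\cQ_K(f,g)$.
\end{proposition}

\begin{proof}
The notation of this proof is not used elsewhere. We may assume $\gamma\ge2$. Until $B$ is fixed, constants do not depend on $B$, and $o(1)$ refers to $B\to\infty$.

\smallskip\noindent{\bf Step 1:} Band-limited averages.
Set $b=1/(4\gamma)$ and
\[
\omega(x)=(1+|x|)^{-d-2s}\exp(-(|x|/B)^b).
\]
Write $\omega_k=\ell_k^{-d}\omega(\cdot/\ell_k)$, and likewise for the functions $\phi,\psi,\chi$ below. Since $|x|^b$ is subadditive, $\omega*\omega\le C\omega$. Also $\omega_1\le CB^{-2s}\omega$ outside the unit ball, and $\int_{|x|\le1}|x|\,\omega_1=o(1)$. Splitting the convolutions at $|x|=1$, we get $\omega_1*\omega\le C\omega$ and
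\begin{equation}\label{approxid}
\psi_1*F=F+o(1)\,\omega\qquad\text{if }|F|+|\nabla F|+|\psi|\le C\omega\text{ and }\textstyle\int\psi=1.
\end{equation}

Pick an even $\vartheta\ge0$ with integral $1$, such that $\hat\vartheta$ is Gevrey of order $\gamma$ and supported in the unit ball. Pick an even $\chi$ such that $\hat\chi$ is Gevrey of order $\gamma$, equals $1$ near $0$, and is supported where $\hat\vartheta>1/2$. The functions $\vartheta$, $\nabla\vartheta$, $\chi$ and the inverse transform of $\hat\chi/\hat\vartheta$ are $O(e^{-c|x|^{1/\gamma}})$.

Let $\phi$ be the multiple of $\vartheta+\eps_0\vartheta*\omega$ with integral $1$, and define $\psi$ by $\hat\psi=\hat\chi/\hat\phi$. For small $\eps_0$ the series $\sum_{j\ge1}(-\eps_0\omega)^{*j}$ is $O(\omega)$. Hence
\[
\phi\approx\omega,\qquad|\nabla\phi|+|\psi|\le C\omega,\qquad\phi*\psi=\chi.
\]

Identify $V_k$ with $\ell_k\mathbb Z^d$ and give each of its points the mass $\ell_k^d$. Kernels, adjoints and scalar products refer to these masses. By Poisson summation, the integral over $V_k$ of a product of two functions with spectra in $\{|\xi|\le1/\ell_k\}$ equals its integral over $\R^d$.

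Let $f_k$ be the restriction of $\phi_k*f$ to $V_k$. Let $P_k:\ell^2(V_k)\to\ell^2(V_{k-1})$ have the kernel $(\phi_{k-1}*\psi_k)(x-y)$. For large $B$ we have $\phi_{k-1}*\chi_k=\phi_{k-1}$, and so, with \eqref{approxid},
\begin{equation}\label{Pk}
P_kf_k=f_{k-1},\qquad P_k1=1,\qquad P_k(x,y)\approx\omega_{k-1}(x-y).
\end{equation}

\smallskip\noindent{\bf Step 2:} Discretization of $K$.
Let $\zeta$ be radial, nondecreasing in $|z|$ and Gevrey, with $\zeta=0$ for $|z|\le1$ and $\zeta=1-e^{-|z|^b}$ for $|z|\ge2$. Let $0\le\eta\le1$ be a radial Gevrey cut-off, equal to $1$ for $|z|\le2$ and to $0$ for $|z|\ge3$. With $z=x-y$, set
\[
K_k(x,y)=K(x,y)\,\zeta(z/\ell_{k-1})+\eps_1\ell_{k-1}^{-d-2s}\eta(z/\ell_{k-1}).
\]
This kernel satisfies (H2) with $|z|$ replaced by $\ell_{k-1}+|z|$.

Rescale so that $\ell_{k-1}=1$. The difference $\zeta(z)-\zeta(z/B)$ is nonnegative, and it is comparable to $\exp(-(|z|/B)^b)$ for $|z|\ge2$. So, for a small fixed $\eps_1$,
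\begin{equation}\label{diffK}
K_k-K_{k-1}\approx\omega(z),\qquad|\nabla(K_k-K_{k-1})|\le C\omega(z).
\end{equation}
Let $r=B+|z|$. At $(x,y)+h$, the function $K_{k-1}$ differs from its Taylor polynomial of degree $j-1$ at $(x,y)$ by at most $C^{j+1}j!^\gamma(|h|/r)^j$. This is Taylor's formula for $|h|\le r/4$, and a term by term bound otherwise. The moments of positive order of $\chi\otimes\chi$ vanish, and its absolute moment of order $j$ is at most $C^{j+1}j!^\gamma$. Optimizing in $j$,
\begin{equation}\label{gev}
|(\chi\otimes\chi)*K_{k-1}-K_{k-1}|\le C\exp(-cr^{2b})=o(1)\,\omega(z).
\end{equation}

Return to the original scale. Let $J_k$ be the operator on $V_k$ with kernel $(\psi_k\otimes\psi_k)*K_k$. This kernel is $O((\ell_{k-1}+|z|)^{-d-2s})$. By Poisson summation, $J_k-P_k^*J_{k-1}P_k$ has the kernel
\[
(\psi_k\otimes\psi_k)*\big[K_k-(\chi_{k-1}\otimes\chi_{k-1})*K_{k-1}\big].
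\]
By \eqref{diffK}, \eqref{gev}, and \eqref{approxid} in each variable, this is comparable to $\ell_{k-1}^{-2s}\omega_{k-1}(z)$.

Let $m_k$ denote multiplication by $J_k1$, which is $O(\ell_{k-1}^{-2s})$. Set
\[
T_k=m_k-J_k,\qquad Q_k=T_k-P_k^*T_{k-1}P_k.
\]
The kernel of $P_k^*m_{k-1}P_k$ is $O(B^{-2s}\ell_{k-1}^{-2s}\omega_{k-1})$. Thus $Q_k$ is symmetric, $Q_k1=0$, and
\begin{equation}\label{Qk}
m_k-Q_k\text{ has a kernel comparable to }\ell_{k-1}^{-2s}\omega_{k-1}.
\end{equation}

\smallskip\noindent{\bf Step 3:} The conductances.
Let $E_k$ be the operator on $V_k$ with kernel $\omega_k(x-y)$. We choose small constants $\eps$ and $\kappa$, and then a large $B$. Set
\[
G_k=\kappa^{-1}\ell_k^{2s}(I+\eps E_k),\quad S_k=(I-G_kQ_k)^{-1},\quad D_k=G_{k-1}-P_kS_kG_kP_k^*.
\]
The sums of a bounded multiplier and a kernel that is $O(\omega_k+\omega_{k-1})$ form a Banach algebra of operators on $V_k$. The kernels that are $O(\omega_{k-1})$ form an ideal in it. In this algebra $G_kQ_k$ has norm $O(\kappa^{-1}B^{-2s})$, so $S_k=I+o(1)$. Therefore
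\begin{align*}
P_kS_k&=P_k+o(1)\,\omega_{k-1},\\
D_k^{-1}&=\kappa\ell_{k-1}^{-2s}\big[I-\eps E_{k-1}+(O(\eps^2)+o(1))\,\omega_{k-1}\big].
\end{align*}
The operators $Q_kS_k$, $S_kG_k$ and $D_k$ are symmetric. Write $u_k$ for the restriction of $u$ to $V_k$, and define
\[
\cN_k(u,u')=\langle Q_kS_ku_k,u'_k\rangle+\big\langle D_k^{-1}(P_kS_ku_k-u_{k-1}),\,P_kS_ku'_k-u'_{k-1}\big\rangle.
\]
This form is symmetric and annihilates constants. So it is the energy of signed conductances, namely the opposites of its off-diagonal entries. In terms of kernels, the opposites of these entries are
\begin{align*}
&\kappa\eps\,\ell_{k-1}^{-2s}(1+O(\eps)+o(1))\,\omega_{k-1}&&\text{on }V_{k-1}\times V_{k-1},\\
&\kappa\,\ell_{k-1}^{-2s}\big[P_k+(O(\eps)+o(1))\,\omega_{k-1}\big]&&\text{on }V_{k-1}\times V_k,\\
&(m_k-Q_k)+\ell_{k-1}^{-2s}\big[(O(\kappa)+o(1))\,\omega_{k-1}+o(1)\,\omega_k\big]&&\text{on }V_k\times V_k.
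\end{align*}
Now add these over $k$. The term $o(1)\,\omega_k$ is absorbed by the first line for $\cN_{k+1}$. The other errors are absorbed thanks to \eqref{Pk} and \eqref{Qk}. So $\cN=\sum_k\cN_k$ has positive conductances within each level and between consecutive levels, and no others. They dominate the absolute values of the conductances of the $\cN_k$, up to a constant. We fix $B$ here, and (N1) and (N2) follow from the formula for $\omega$.

\smallskip\noindent{\bf Step 4:} The harmonic functions.
Set $i_k=T_kf_k$ and $u_k=f_k-G_ki_k$. By \eqref{Pk}, $i_k=Q_kf_k+P_k^*i_{k-1}$. Hence
\[
S_ku_k=f_k-S_kG_kP_k^*i_{k-1},\qquad P_kS_ku_k-u_{k-1}=D_ki_{k-1}.
\]
Since $S_k^*=I+Q_kS_kG_k$, we obtain
\begin{equation}\label{tele}
\cN_k(u,u')=\langle i_k,u'_k\rangle-\langle i_{k-1},u'_{k-1}\rangle.
\end{equation}

The levels $k-1$ and $k$ contribute $O(\ell_k^{-2s}\min(1,\ell_k^2))$ to the energy of the function $(f_k)_k$, which is therefore finite. Fix $s<s'<\min(1,2s)$. For $k\ge0$,
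\[
\|i_k\|_2+\|i_k\|_\infty\le C\int(\ell_k+|z|)^{-d-2s}\min(1,\ell_k+|z|)\,dz\le C\ell_k^{s'-2s},
\]
while $\|i_k\|_2\le C\ell_k^{-2s}$ for $k<0$. So $\sum_k\ell_k^{-2s}\|G_ki_k\|_2^2<\infty$, and $\|G_ki_k\|_\infty\to0$ as $k\to+\infty$. Thus $u$ has finite energy and boundary values $f$. It is harmonic by \eqref{tele}.

Finally take $u'_k=g_k$. Then $\langle i_k,g_k\rangle\to0$ as $k\to-\infty$. Moreover $\langle i_k,g_k\rangle$ is a Riemann sum for \eqref{QK}, with $J_k,f_k,g_k$ in place of $K,f,g$. As $k\to+\infty$, $J_k\to K$ locally uniformly off the diagonal, so $\langle i_k,g_k\rangle\to\cQ_K(f,g)$ by dominated convergence. We conclude by summing \eqref{tele}.
\end{proof}

\section{From networks to elliptic operators}

We work on cylinders $\cC_j=\HH\times[0,\pi]^j$ with the product metric. The measure $\mu$ is $t^{-1-2s}dx\,dt$ times the normalized Lebesgue measure of the cube. Integrals and divergences refer to $\mu$. Test functions have compact support but need not vanish on the faces of the cube. So our equations include a Neumann condition there, and local estimates near the faces follow by even reflection.

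\begin{proposition}\label{Preal}
For every network there are an elliptic matrix $A$ on some $\cC_j$ and functions $\Phi_p$, $p\in V$, with the following properties. The $\Phi_p$ are uniformly bounded, each is supported within a fixed distance of $p$, $\int|\nabla\Phi_p|^2\le C\pi_p$, and $\sum\Phi_p=1$. Write $\Phi u=\sum u_p\Phi_p$. For each harmonic $u$ of finite energy there is $y\in H^1(\cC_j,\mu)$ such that $\dv A\nabla(\Phi u+y)=0$ and
\[
\int A\nabla(\Phi u+y)\cdot\nabla\Phi u'=\cN(u,u')\qquad\text{for all $u'$ of finite energy.}
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{Main1}]
Apply Proposition \ref{Preal} to the network of Proposition \ref{Pnet}, and set $n=d+1+j$. In polar coordinates $\Omega=\HH\times\mathbb S^j$. The energy of $W$ is then the energy for the product metric and the measure $t^{-1-2s}dx\,dt\,d\mathcal H^j$.

Choose a bi-Lipschitz map from the closed upper hemisphere onto $[0,\pi]^j$. Use it to transport the bilinear form of $A$ to half of $\Omega$, and extend the form by reflection. After multiplication by $\frac12$, we get an elliptic matrix on $\Omega$ whose form on even functions is the original one. Even extensions of solutions are solutions, because odd test functions contribute nothing.

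Let $f,g,u,u'$ be as in Proposition \ref{Pnet}. The functions $\Phi u$ and $\Phi u'$ have finite energy by (N2), and they tend uniformly to $f$ and $g$ as $t\to0$. Since $\HH$ is complete, $y$ is a limit in $H^1$ of compactly supported functions, so it corresponds to an element of $W_0$. Thus $\Phi u+y$ corresponds to $u_f$, and $\cD_A(f,g)=\cN(u,u')=\cQ_K(f,g)$. The identity extends to $H$ by density.
\end{proof}

The next three sections prove Proposition \ref{Preal}. We shall choose, in this order, a large $\lambda$, a small $\alpha$, a large $R_0$, a small $h$, and a large $R$. Our conventions on constants are as follows.
\begin{itemize}
\item $C$ depends only on the network.
\item $C'$ may also depend on $\lambda$ and $R_0$.
\item $C_h$ may depend on everything except $R$.
\item $o(1)$ is a quantity that is as small as we like, uniformly on $\HH$, if $h$ is small and then $R$ is large.
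\end{itemize}

We use some elementary facts freely. We have $\mu(B(p,1))\approx\pi_p$ and $\pi_p\le e^{C\dd(p,q)}\pi_q$. A ball $B(p,r)$ contains between $C^{-1}e^{r/C}$ and $Ce^{Cr}$ vertices. Any two vertices $p,q$ are joined by a simple path of at most $C\dd(p,q)$ steps between neighbors, and we fix one such path for each pair.

\section{An approximate realization}\label{Sapp}

In this section we work on $Z=\cC_1$, with last coordinate $\tau$. We write $B(p,r)$ for the product of a hyperbolic ball with $[0,\pi]$.

A \emph{link} is a pair of vertices at distance at most $R_0$. An \emph{edge} is a pair of neighbors. Orient each link $e$ from $e^-$ to $e^+$, and set $u_e=u_{e^+}-u_{e^-}$. We identify $e$ with $e^-$ in expressions such as $\pi_e$, $\dd(e,e')$ and $B(e,r)$.

\subsection{Nodes and tubes}
Choose disjoint closed balls $D_e\subset\HH$, one for each link, within distance $1$ of $e$. The \emph{tube} of $e$ is $T_e=D_e\times[1,2]$. Choose disjoint, connected, smooth, compact \emph{nodes} $N_p\subset B(p,R_0+C)$ in the interior of $Z$. We require that $N_{e^-}$ coincide with $\{\tau\le1\}$ near the bottom of $T_e$, that $N_{e^+}$ coincide with $\{\tau\ge2\}$ near its top, and that nodes and tubes have no other contact. Since $\dim Z\ge3$, thickened stars will do. Fix smooth functions $\rho_p\ge0$ with integral $1$, supported in the interior of $N_p$.

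We first do this for the edges alone, independently of $R_0$. For some $\eta>0$, the cylinder $D_e\times[1-\eta,2+\eta]$ then lies in $N_{e^-}\cup T_e\cup N_{e^+}$. For each edge we also fix three sets.
\begin{itemize}
\item The \emph{road} $O_e$ is a connected Lipschitz domain. It is the union of $\frac14D_e\times(1-\eta,2+\eta)$ and two domains that are relatively compact in the interiors of $N_{e^\pm}$. These two domains contain the supports of $\rho_{e^\pm}$ and the two bases of $\frac12D_e\times[1-\eta,2+\eta]$.
\item The \emph{gate} is $G_e=\frac14D_e\times(1.4,1.6)$.
\item The \emph{site} $S_e$ is a closed ball, of a fixed radius $r_*\le\frac12$, such that $3S_e\subset(\frac34D_e\setminus\frac12D_e)\times(1.4,1.6)$.
\end{itemize}
We then add the tubes and arms for the other links, away from the cylinders above. We take them so thin that $N_p$ and its tubes have measure at most $C\pi_p$. The vertices form finitely many local patterns, so we can use only finitely many shapes up to isometries of $\HH$. All estimates below are therefore uniform in $p$.

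Let $b_e(x,t)\ge0$ be smooth and supported in $D_e$, with $\int_{T_e}b_e=c_{e^-e^+}$. We take it to be a multiple of a fixed profile which, for an edge, is constant on $\frac34D_e$. Set $b=\sum b_e\1_{T_e}$.

Let $\nu$ be the minimum of $r_0$ and the signed distance to the boundary of $\bigcup N_p$, counted positively inside. Here $r_0=r_0(R_0)$ is so small that the \emph{cores} $N_p\cap\{\nu=r_0\}$ are smooth and connected, and contain a fixed neighborhood of the two end domains of each road. Our conductivity is
\[
a=\max\big(b,\,(1+\sup b)\,e^{\nu/h}\big).
\]
Set $L=\dv a\nabla$ and $\cE(\phi,\phi')=\int a\nabla\phi\cdot\nabla\phi'$.

The function $a$ is Lipschitz and $C_h^{-1}\le a\le C_h$. As $h\to0$, it tends to infinity inside the nodes and boundedly to $b$ outside. For an edge $e$ and small $h$, we have $a\ge C^{-1}$ on $O_e$. Moreover $a$ is a constant comparable to $1$ on the \emph{box} $\frac34D_e\times(1.1,1.9)$.

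Finally, fix a Lipschitz partition of unity $(\chi_p)$, independent of $h$. We take $\chi_p=1$ on $N_p$, and $\chi_{e^+}=\tau-1=1-\chi_{e^-}$ on $T_e$. It is obtained by modifying a standard partition in a thin neighborhood of the nodes and tubes. So $\chi_p$ is supported in $B(p,R_0+C)$ and $\int\chi_p\le C\pi_p$. We have
\begin{equation}\label{Echi}
-\cE(\chi_p,\chi_q)=c_{pq}\1_{\dd(p,q)\le R_0}+o(1)\pi_p\quad(p\ne q),\qquad\cE(\chi_p,\chi_p)\le C\pi_p.
\end{equation}

\subsection{A localized basis}

\begin{lemma}\label{Lbasis}
There are functions $\Phi_p$, supported in $B(p,2R)$ and bounded by $C_h$, with $\sum\Phi_p=1$ and $\int\rho_q\Phi_p=\delta_{pq}$, such that
\begin{enumerate}
\item[(i)] for $p\ne q$, the numbers $\wt c_{pq}=-\cE(\Phi_p,\Phi_q)$ satisfy
\[|\wt c_{pq}-c_{pq}\1_{\dd(p,q)\le R_0}|\le o(1)\,\pi_pe^{-\lambda\dd(p,q)};\]
\item[(ii)] $|\nabla(\Phi_p-\chi_p)|\le o(1)\,e^{-\lambda\dd(p,e)}$ on each site $S_e$;
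\item[(iii)] $g_p=-L\Phi_p-\sum_q\cE(\Phi_p,\Phi_q)\rho_q$ is a function, and $|g_p|\le C_he^{-\lambda R}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal H_0$ be the space of finite energy functions $\phi$ such that $\int\rho_p\phi=0$ for all $p$. It is contained in $L^2$ by the Poincar\'e inequality.

Outside the cores $|\nabla\nu|=1$ almost everywhere. There we also have $\dv\nabla\nu\ge-C'$, because the distance to the nodes is semiconcave. Hence $\dv(e^{\nu/h}\nabla\nu)\ge(h^{-1}-C')e^{\nu/h}$ outside the cores. Multiply by $\phi^2$, where $\phi\in\mathcal H_0$, and integrate by parts. The terms on the boundaries of the cores are controlled by the trace and Poincar\'e inequalities in the cores. Since $a$ is a constant multiple of $e^{\nu/h}$ outside the tubes, we get
\begin{equation}\label{Hardy}
\int_{Z\setminus(\text{cores}\,\cup\,\text{tubes})}a\phi^2\le C'h\,\cE(\phi,\phi)\qquad\text{for }\phi\in\mathcal H_0.
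\end{equation}

Define $\xi_{pq}\in\mathcal H_0$ by $\cE(\xi_{pq},\phi)=-\int a\chi_q\nabla\chi_p\cdot\nabla\phi$ for $\phi\in\mathcal H_0$. It vanishes unless $\dd(p,q)\le C'$, and $\sum_p\xi_{pq}=0$.

Let $\dd_q$ be a smooth function, constant on each core and each tube, with $|\dd_q-\dd(\cdot,q)|+|\nabla\dd_q|+|\nabla^2\dd_q|\le C'$. Multiplication by a bounded Lipschitz function of $\dd_q$ preserves $\mathcal H_0$. We test with $e^{8\lambda\dd_q}\xi_{pq}$, first truncating $\dd_q$. For small $h$, \eqref{Hardy} absorbs the terms that contain $\nabla\dd_q$, and
\begin{equation}\label{Agmon}
\int e^{8\lambda\dd_q}a|\nabla\xi_{pq}|^2\le C'\pi_q.
\end{equation}
Outside the support of $\chi_q$ we have $-L\xi_{pq}=\sum_{q'}\cE(\xi_{pq},\chi_{q'})\rho_{q'}$, as soon as we are at distance $C'$ from $q$. So \eqref{Agmon} and local elliptic estimates give $|\xi_{pq}|\le C_h$ everywhere, and
\begin{equation}\label{ptw}
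|\xi_{pq}|+|\nabla\xi_{pq}|+|L\xi_{pq}|\le C_he^{-3\lambda\dd_q}\qquad\text{where }\dd_q\ge C'.
\end{equation}

Set $\xi_p=\sum_q\xi_{pq}$. For $\phi\in\mathcal H_0$, the $L^1$ trace and Poincar\'e inequalities in the nodes give
\[
\Big|\int_{T_e}b_e\partial_\tau\phi\Big|\le C'\int_{N_{e^-}\cup N_{e^+}}|\nabla\phi|\le o(1)\,\pi_e^{1/2}\cE(\phi,\phi)^{1/2},
\]
because $\int_{N_p}a^{-1}=o(1)\pi_p$. Outside the nodes $0\le a-b\to0$, so the same bound holds for $\cE(\chi_p,\phi)$. Taking $\phi=\xi_p$, we get $\cE(\xi_p,\xi_p)=o(1)\pi_p$. With \eqref{Agmon}, this yields
\begin{equation}\label{small}
\int_{Z\setminus B(p,r)}a|\nabla\xi_p|^2\le o(1)\,\pi_pe^{-6\lambda r}\qquad\text{for }r\ge0.
\end{equation}

Let $\zeta$ be smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Set
\[
\Phi_p=\chi_p+\sum_q\zeta(\dd_q-R)\,\xi_{pq}=\chi_p+\xi_p+\Delta_p.
\]
The support, the bound, the sum and the averages are as announced. By \eqref{ptw}, at distance $r$ from $p$,
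\[
|\Delta_p|+|\nabla\Delta_p|+|L\Delta_p|\le C_he^{-3\lambda\max(r,R)}.
\]
Now (i) follows from \eqref{Echi} and \eqref{small}. In a box $a$ is constant and $L\xi_p=0$, so (ii) follows from \eqref{small} and the interior gradient estimate.

Finally $\chi_p+\xi_p$ is $\cE$-orthogonal to $\mathcal H_0$, so $-L(\chi_p+\xi_p)=\sum_q\cE(\chi_p+\xi_p,\Phi_q)\rho_q$. Thus $g_p=-L\Delta_p-\sum_q\cE(\Delta_p,\Phi_q)\rho_q$, which gives (iii).
\end{proof}

\subsection{The missing flux}
From now on $e$ and $e'$ denote edges. Fix smooth fields $F_e$, compactly supported in $O_e$, with $|F_e|\le C$ and $\dv F_e=\pi_e(\rho_{e^-}-\rho_{e^+})$. Write $\bar\phi_p=\int\rho_p\phi$.

\begin{lemma}\label{Lflux}
There are a radius $R_1\le CR$, numbers $t_{ee'}$, and fields $X_e^0=Y_e+\sum_{e'}t'_{e'e}F_{e'}$ supported in $B(e,R_1)$, with
\begin{gather*}
|t_{ee'}|\le C\exp\big(-e^{(R_0+\dd(e,e'))/C}\big),\qquad|t'_{ee'}|\le o(1)\,e^{-\lambda\dd(e,e')/C},\\
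|Y_e|+|\dv Y_e|\le C_he^{-\lambda R/2},
\end{gather*}
such that the following holds for every $u$ of finite energy. The field
\[
\cF=\sum_eu_eX_e^0+\sum_{e,e'}t_{ee'}u_{e'}F_e
\]
satisfies
\begin{equation}\label{flux}
\int(a\nabla\Phi u+\cF)\cdot\nabla\phi=\cN(u,\bar\phi)
\end{equation}
when $\phi$ is a test function, and also when $\phi=\Phi u'$ with $u'$ of finite energy. In addition,
\begin{equation}\label{read}
u_e=\gamma_e\,\partial_\tau\Phi u+\sum_{e'\ne e}\eps_{ee'}u_{e'}\qquad\text{on }S_e.
\end{equation}
The functions $\gamma_e$ and $\eps_{ee'}$ do not depend on $u$. They satisfy $|\gamma_e|\le2$ and $|\eps_{ee'}|\le o(1)e^{-\lambda\dd(e,e')/C}$, and $\eps_{ee'}=0$ if $\dd(e,e')>R_1$.
\end{lemma}

\begin{proof}
Let $\wt\cN$ be the form with the signed conductances $\wt c_{pq}$. Split $c_{pq}-\wt c_{pq}$ into $c_{pq}\1_{\dd(p,q)>R_0}$ and the difference estimated in Lemma \ref{Lbasis}(i). Write $u_p-u_q$ and $\bar\phi_p-\bar\phi_q$ as sums along the path from $p$ to $q$. This gives
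\[
\cN(u,\bar\phi)-\wt\cN(u,\bar\phi)=\sum_{e,e'}(t_{ee'}+t'_{ee'})\,u_{e'}\int F_e\cdot\nabla\phi.
\]
If the path from $p$ to $q$ contains $e$ and $e'$, then $\dd(p,q)\ge\dd(e,e')/C$. At most $Ce^{Cr}$ pairs at distance at most $r$ have a path through $e$. The bounds on $t$ and $t'$ follow from (N1) and Lemma \ref{Lbasis}(i), for large $\lambda$.

We have $\sum_pg_p=0$ and $\int g_p\Phi_q=0$. Hence
\[
-L\Phi u=\sum_q\cE(\Phi u,\Phi_q)\rho_q+\sum_{p,q}(u_p-u_q)\Phi_qg_p,
\]
and each $\Phi_qg_p$ has mean zero. It is supported in $B(q,2R)$, which is convex in Euclidean coordinates and has eccentricity at most $e^{CR}$. So Bogovskii's integral formula gives a field $Y_{pq}$, supported in the closure of this set, with $\dv Y_{pq}=\Phi_qg_p$ and $|Y_{pq}|\le C_he^{(C-\lambda)R}$. Expanding along paths, we write $\sum(u_p-u_q)Y_{pq}=\sum u_eY_e$. This proves the bound on $Y_e$, and \eqref{flux} for test functions.

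Now let $\phi=\Phi u'$, so that $\bar\phi=u'$. Since $\sum\nabla\Phi_p=0$, we have $\cE(\Phi u,\Phi u')=\wt\cN(u,u')$. The fields $Y_{pq}$ contribute the absolutely convergent sum
\[
-\sum_{p,q,q'}(u_p-u_q)(u'_{q'}-u'_q)\int g_p\Phi_q\Phi_{q'}.
\]
Symmetrizing in $q$ and $q'$ replaces $u_p-u_q$ by $\frac12(u_{q'}-u_q)$. The sum over $p$ then vanishes, and \eqref{flux} follows.

On $S_e$ we have $\partial_\tau\Phi u=u_e+\sum_p(u_p-u_{e^-})\,\partial_\tau(\Phi_p-\chi_p)$. To get \eqref{read}, expand along paths, use Lemma \ref{Lbasis}(ii), and solve for $u_e$.
\end{proof}

The last lemma of this section is a lower bound that does not deteriorate with $h$ or $R_0$.

\begin{lemma}\label{Lprop}
Let $k\ge1$. Let $v\ge0$ be a supersolution of $-L+k^2$ in $B(e,2R_0)\setminus\bigcup_{e'}2S_{e'}$. Suppose that $v\ge1$ on $G_e$, or on the support of one of $\rho_{e^\pm}$. Then $v\ge e^{-Ck}$ on $O_e$.
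\end{lemma}

\begin{proof}
Adding a small constant, we may assume $v>0$. Let $\zeta$ be $\chi_{e^-}+\chi_{e^+}$ times a cut-off that vanishes near the balls $2S_{e'}$ and equals $1$ outside the balls $3S_{e'}$. Then $\zeta=1$ on $O_e$. We test with $\zeta^2/v$, as in Moser's logarithmic estimate, and use \eqref{Echi}:
\[
\int a\zeta^2|\nabla\log v|^2\le4\cE(\zeta,\zeta)+2k^2\int\zeta^2\le Ck^2\pi_e.
\]
The negative part of $\log v$ vanishes on a fixed portion of $O_e$. By the Poincar\'e inequality, its mean square on $O_e$ is at most $Ck^2$. So $v\ge e^{-Ck}$ on half of each end domain of $O_e$.

Near these domains $a$ is a constant larger than $1$. The weak Harnack inequality, along chains of $Ck$ balls of radius $1/(Ck)$, gives $v\ge e^{-Ck}$ on all of both domains.

On $\frac12D_e\times(1-\eta,1.9)$, $a$ is a nonincreasing function of $\tau$ alone, and $a\ge C^{-1}$. Let $\Theta$ be the first Dirichlet eigenfunction of $\frac12D_e$. Then $\Theta\,(e^{-k'\tau}-e^{-1.9k'})$ is a subsolution of $-L+k^2$ on this cylinder if $k'=Ck$. The maximum principle gives the bound on $\frac14D_e\times(1-\eta,1.6)$. The other half of the road is treated in the same way.
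\end{proof}

\section{Solutions with compact support}\label{Scar}

We add variables $\theta=(\theta_1,\dots,\theta_4)$, with each $\theta_\iota\in[0,\pi]^m$. The integer $m$ will depend only on the network. Set $\wt Z=Z\times[0,\pi]^{4m}$ and $\wt L=L+\Delta_\theta$. Further variables $\sigma\in[0,\pi]$ will carry oscillations, and $\ee_\sigma$ denotes the corresponding unit vector.

Let $X$ be a field that does not depend on $\sigma$ and has no component along $\ee_\sigma$. For an integer $k\ge1$, set
\begin{equation}\label{sharp}
X^\sharp=2\sin^2(k\sigma)\,X+k^{-1}\sin(k\sigma)\cos(k\sigma)\,(\dv X)\,\ee_\sigma.
\end{equation}
Then $X^\sharp$ has the same divergence and the same $\sigma$-average as $X$. Its advantage is that it contains the factor $\sin k\sigma$, as does the derivative of $\cos k\sigma$.

\begin{lemma}\label{Lwall}
Let $\cO\subset\wt Z$ be bounded and relatively open, and let $k\ge1$ be an integer. Let $\cO'$ be the set of points at distance more than $r_*/k$ from $\wt Z\setminus\cO$. Let $E\subset\cO'$ and $\alpha>0$. There are a function $y$ and a $2\times2$ matrix $\cB$ on $\wt Z\times[0,\pi]^2$, with last coordinates $(\sigma,\sigma')$, such that
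\begin{equation}\label{eqy}
\wt Ly+\dv_{\sigma,\sigma'}(\cB\nabla_{\sigma,\sigma'}y)=-\alpha\1_E\cos k\sigma
\end{equation}
on the whole space, and
\begin{enumerate}
\item[(i)] $\cB\xi\cdot\xi\ge|\xi|^2$ and $|\cB|\le C_h$;
\item[(ii)] $y$ vanishes outside $\cO$, has zero average in $(\sigma,\sigma')$, and $\|y\|_{H^1}^2\le C_h\alpha^2\mu(E)$;
\item[(iii)] over $\cO'$ we have $y=v\cos k\sigma$, where $0\le v\le\alpha$ and $-\wt Lv+k^2v=\alpha\1_E$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $r$ be a regularized distance to $\wt Z\setminus\cO$, even across the faces, and let $\Lambda$ be large. Set $q=k^2$ on $\cO'$ and $q=\Lambda^2r^{-2}$ on $\cO\setminus\cO'$. Let $v$ be the variational solution of $-\wt Lv+qv=\alpha\1_E$ that vanishes outside $\cO$. Then $0\le v\le\alpha$ and $\int(|\nabla v|^2+qv^2)\le C_h\alpha^2\mu(E)$.

For large $\Lambda$, $r^3$ is a supersolution in $\cO\setminus\cO'$, so $v=O(r^3)$. Consider the points within $r_*/(2k)$ of $\wt Z\setminus\cO$. There the Harnack inequality and the gradient estimate, on balls of radius $r/\Lambda$, give $|\nabla v|\le C_h\Lambda v/r$.

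Take a smooth partition of unity $(\eta_j)_{j\ge0}$ in the variable $r$, in which only consecutive functions overlap. We take $\eta_0=1$ at distance at least $r_*/(2k)$ from $\wt Z\setminus\cO$. For $j\ge1$, $\eta_j$ is a standard bump supported where $r\approx2^{-j}/k$. Let $\sigma_j$ be $\sigma$ for even $j$ and $\sigma'$ for odd $j$, and set
\[
y=v\sum_j\eta_j\cos(2^jk\sigma_j).
\]
Then (ii) and (iii) hold, and
\[
\wt Ly=qy-\alpha\1_E\cos k\sigma+\sum_jf_j\cos(2^jk\sigma_j).
\]
Here $f_j$ is supported where $\eta_j$ is not locally constant, and $|f_j|\le C_h\Lambda r^{-2}v$ with a constant independent of $\Lambda$.

At each point of $\cO$ at most two indices occur, and they use different variables. Let $\cB_0$ be the diagonal matrix whose entry for $\sigma_j$ is $q\,(2^jk)^{-2}$. If only one index occurs, we use this value for both entries. Then $\dv(\cB_0\nabla_{\sigma,\sigma'}y)=-qy$. We have $\cB_0=I$ on $\cO'$ and $\cB_0\approx\Lambda^2I$ on $\cO\setminus\cO'$.

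To cancel the terms $f_j$, pick at each point an index $i$ with $\eta_i\ge\frac12$. The term $-f_j\cos(2^jk\sigma_j)$ is the divergence of $-f_j(2^jk)^{-1}\sin(2^jk\sigma_j)\,\ee_{\sigma_j}$. For $j\ne i$, we apply \eqref{sharp} to this field, with the variable $\sigma_i$ and the frequency $2^ik$. The sum $\Xi$ of the resulting fields satisfies
\[
|\Xi|\le C_h\Lambda r^{-1}v\,|\sin(2^ik\sigma_i)|\le C_h\Lambda\,|\nabla_{\sigma,\sigma'}y|.
\]
So $\Xi=\cB_1\nabla_{\sigma,\sigma'}y$ with $|\cB_1|\le C_h\Lambda$ and $\cB_1=0$ on $\cO'$. Set $\cB=\cB_0+\cB_1$ over $\cO$ and $\cB=I$ elsewhere. Then (i) holds once $\Lambda$ is fixed large enough, independently of $\cO$ and $k$.

We have proved \eqref{eqy} over $\cO$. It holds across the boundary of $\cO$ because $|\nabla y|=O(r^2)$.
\end{proof}

We call $y$ a \emph{carrier}, with region $\cO$, frequency $k$, source $E$, strength $\alpha$ and amplitude $v$. The right-hand side of \eqref{eqy} is $-\dv P$, where
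\begin{equation}\label{defP}
P=\alpha\1_E\,k^{-1}\sin(k\sigma)\,\ee_\sigma,\qquad|P|+|\dv P|\le2\alpha.
\end{equation}
If a solution contains the term $cy$, then the number $c$ can be read from its $\sigma$-derivative in $\cO'$. By \eqref{sharp}, a matrix can then turn this derivative into a flux $cX^\sharp$. That flux can correct an error, or it can feed the source of another carrier.

\section{Construction of the matrix}\label{Smat}

Let $u$ be harmonic and of finite energy. We define a family of carriers $y_i$ that does not depend on $u$. To each we attach a number $u_i$, linear in $u$, and a field $X_i$. We write $\cO_i,k_i,E_i,v_i,\sigma_i,P_i$ for the objects of Section \ref{Scar}.

\subsection{The carriers of the differences}
For each edge $e$ there is a carrier $y_e$, with frequency $1$, source $S_e$ and strength $\alpha$. Its number is $u_e$. Its region is
\[
\cO_e=B(e,R_2)\setminus\bigcup\{S_{e'}:\dd(e,e')>R_2-2\},
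\]
with no restriction on $\theta$. Here $R_2=CR$ is a large multiple of $R_1+R$. Each site either is disjoint from $\cO_e$ or has its double in $\cO_e'$.

Comparison in the box of $e$ gives $v_e\ge\alpha/C$ on $G_e\cup S_e$. Next we apply Lemma \ref{Lprop} along paths, and then the Harnack inequality. We obtain
\begin{equation}\label{low1}
\begin{aligned}
v_e&\ge\alpha\,e^{-C(1+\dd(e,e'))}&&\text{on }O_{e'}\cup S_{e'},\text{ if }\dd(e,e')\le R_1+C,\\
v_e&\ge C_h^{-1}e^{-CR}&&\text{on }B(e,R_1).
\end{aligned}
\end{equation}
By the gradient estimate in the boxes,
\begin{equation}\label{gradv}
|\partial_\tau v_e|\le Cv_e\qquad\text{on every site contained in }\cO_e.
\end{equation}

\subsection{The carriers of the infinite sums}
The sum $\sum_{e'}t_{ee'}u_{e'}$ has infinitely many terms, but only finitely many carriers can overlap at a point. So we add the terms along a binary tree, and keep the partial sums apart by means of $\theta$.

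For each $e$, list all edges as $e_1,e_2,\dots$ by increasing distance to $e$, and set $e_0=e$. Let $n_j=\max(j,1)\exp(R_0)$. Then $\dd(e,e_j)\le C\log n_j$. By Lemma \ref{Lflux}, there is $\eps\in(0,1)$, depending only on the network, such that
\begin{equation}\label{tj}
|t_{ee_j}|\le C\exp(-n_j^{4\eps}).
\end{equation}
For $j\ge1$, let $u_{e,j}$ be the sum of $t_{ee_i}u_{e_i}$ over the descendants $i$ of $j$ in the binary tree, $j$ included. Thus
\begin{equation}\label{rec}
u_{e,j}=t_{ee_j}u_{e_j}+u_{e,2j}+u_{e,2j+1},\qquad u_{e,0}:=u_{e,1}=\sum_{e'}t_{ee'}u_{e'}.
\end{equation}
We define carriers $y_{e,j}$, $j\ge0$, with these numbers. The projection on $Z$ of the region of $y_{e,j}$ is $B(e,C\log n_j)\setminus\bigcup S_{e'}$. The constant is so large that this ball contains the $3R_0$-neighborhood of the path from $e_j$ to $e_{\lfloor j/2\rfloor}$.

Let $j\ge1$. Give $j$ a color $\iota(j)\in\{1,\dots,4\}$ that records the parities of $j$ and $\lfloor\log_2j\rfloor$. Then $j$, $2j$ and $2j+1$ have different colors. If $2^l\le n_j<2^{l+1}$, the frequency is $k_j=\lceil2^{\eps l}\rceil$. We restrict the region by the condition $\theta_{\iota(j)}\in I_{e,j}$, where $I_{e,j}\subset[0,\pi]^m$ is an open cube of side $8/k_j$.

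We can choose these cubes so that regions of the same color are disjoint. Indeed, reserve for each $l$ a slab of width $8/\lceil2^{\eps l}\rceil$ in $[0,\pi]^m$. These slabs fit side by side when $R_0$ is large. Each contains at least $(2^{\eps l}/4)^{m-1}$ disjoint cubes. Among the pairs $(e,j)$ with a given $l$, each ball $B(e,C\log n_j)$ meets at most $2^{Cl}$ others. So a greedy choice succeeds if $m\ge2+2C/\eps$. This fixes $m$.

The source of $y_{e,j}$ is
\[
E_{e,j}=G_{e_j}\times\{\theta:\ \theta_{\iota(i)}\in\tfrac14I_{e,i}\ \text{ for }i=j,\,2j,\,2j+1\}.
\]
The carrier $y_{e,0}$ has frequency $1$ and no restriction on $\theta$. Its source is $E_{e,0}=G_e\times\{\theta_{\iota(1)}\in\frac14I_{e,1}\}$. The strengths are
\[
\alpha_0=\exp(2n_0^{2\eps}),\qquad\alpha_j=\alpha_{\lfloor j/2\rfloor}\exp(2n_j^{2\eps}).
\]
For large $R_0$ they satisfy $\alpha_j\le\exp(n_j^{3\eps})$. We claim that
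\begin{equation}\label{low2}
v_{e,j}\ge\alpha_j\exp(-n_j^{2\eps})\quad\text{on }E_{e,\lfloor j/2\rfloor}\text{ if }j\ge1,\ \text{ and over }O_e\text{ if }j=0.
\end{equation}

Let $j\ge1$. The source contains a ball of radius $1/(Ck_j)$. A Harnack chain of length $Ck_j$ in the box of $e_j$ gives $v_{e,j}\ge\alpha_je^{-Ck_j}$ on $G_{e_j}\times\{\theta_{\iota(j)}\in\frac12I_{e,j}\}$.

Let $\Theta(\theta_{\iota(j)})$ be the first Dirichlet eigenfunction of $\frac12I_{e,j}$, with maximum $1$. Its eigenvalue is at most $Ck_j^2$. Let $v^0$ be the equilibrium potential of $G_{e_j}$ for $-L+(C+1)k_j^2$ in the projection of $\cO'_{e,j}$ on $Z$. Then $v^0\Theta$ is a subsolution of $-\wt L+k_j^2$ away from $G_{e_j}$. By the maximum principle, $v_{e,j}\ge\alpha_je^{-Ck_j}v^0\Theta$.

Lemma \ref{Lprop}, used $C\log n_j$ times, gives $v^0\ge\exp(-Ck_j\log n_j)$ on the road of $e_{\lfloor j/2\rfloor}$. Since $k_j\le2n_j^\eps$, this proves \eqref{low2} for large $R_0$. For $j=0$ the proof is the same, with $\Theta=1$ and with $k_1$ in place of $k_j$.

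\subsection{The matrix}
The regions of the carriers $y_e$ and $y_{e,0}$ have bounded diameters. So all the carriers split into finitely many classes, in each of which the regions are disjoint. Give each class its own pair of variables $(\sigma,\sigma')$. Together with $\tau$ and $\theta$, these variables define the cylinder of Proposition \ref{Preal}. Set
\[
y=\sum_iu_iy_i.
\]
We check that $y\in H^1$. The overlap is bounded, so by Lemma \ref{Lwall}(ii) it is enough to consider $\sum\pi_eu_e^2$ and $\sum\alpha_j^2\pi_{e_j}u_{e,j}^2$. The first sum is finite by (N2). For the second, \eqref{tj} gives
\[
\alpha_j\pi_{e_j}^{1/2}|u_{e,j}|\le C\sum_{i\ge\max(j,1)}\exp(-\tfrac12n_i^{4\eps})\,\pi_{e_i}^{1/2}|u_{e_i}|,
\]
and we conclude by Schur's test.

The fields attached to the carriers are
\begin{align*}
X_{e,0}&=F_e,\qquad\qquad X_{e,j}=P_{e,\lfloor j/2\rfloor}\quad(j\ge1),\\
X_e&=X_e^0+\sum_{e'\ne e}\eps_{e'e}P_{e'}+\sum_{(e',j):\ j\ge1,\ e'_j=e}t_{e'e}P_{e',j}.
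\end{align*}
Each $X_i$ vanishes outside $\cO_i'$. It does not involve $\sigma_i$, because overlapping carriers use different variables. Let $X_i^\sharp$ be given by \eqref{sharp}, with $\sigma_i$ and $k_i$.

Let $A_0$ be the diagonal matrix equal to $a$ in the directions of $Z$ and to $1$ in all others. We define $A=A_1+A_2+A_3$ as follows.

The matrix $A_1$ is $A_0$, except that over $\cO_i$ the block of $(\sigma_i,\sigma_i')$ is the matrix $\cB_i$ of Lemma \ref{Lwall}. Thus $A_1\xi\cdot\xi\ge A_0\xi\cdot\xi$.

The matrix $A_2$ reads the numbers $u_e$. It vanishes outside the sites, and over $S_e$
\[
A_2\xi=\alpha\gamma_e\Big[\sin\sigma_e\;\xi_\tau\,\ee_{\sigma_e}+\cos\sigma_e\sum_{e':\,S_e\subset\cO_{e'}}\frac{\partial_\tau v_{e'}}{v_{e'}}\,\xi_{\sigma_{e'}}\ee_{\sigma_{e'}}\Big].
\]

The matrix $A_3$ writes the fields:
\[
A_3\xi=-\sum_i\frac{\xi_{\sigma_i}}{k_iv_i\sin(k_i\sigma_i)}\,X_i^\sharp.
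\]

\begin{lemma}
The parameters can be chosen so that $A$ is elliptic.
\end{lemma}

\begin{proof}
It is enough to show that $A_0^{-1/2}A_2A_0^{-1/2}$ and $A_0^{-1/2}A_3A_0^{-1/2}$ have norms at most $\frac14$.

The sum in $A_2$ is a diagonal matrix, and $a\approx1$ on the sites. By \eqref{gradv} the first norm is at most $C\alpha$. This fixes $\alpha$.

The variables $\sigma_i$ that occur in $A_3$ at a given point are distinct. So by \eqref{sharp} and the Cauchy--Schwarz inequality, the second norm is at most
\[
2\Big(\sum_iv_i^{-2}\big(|A_0^{-1/2}X_i|+|\dv X_i|\big)^2\Big)^{1/2}.
\]
We split the fields into three groups.

The first group consists of the $X_{e,j}$ and the last sum in $X_e$. At most $C$ of these terms are nonzero at a point. By \eqref{defP} and \eqref{low2}, each $X_{e,j}$ contributes at most $C\exp(-n_j^{2\eps})$. The last sum in $X_e$ is supported over $G_e$, where $v_e\ge\alpha/C$. By \eqref{tj}, each of its terms contributes at most $C\alpha^{-1}\exp(n_j^{3\eps}-n_j^{4\eps})$. So this group is small if $R_0$ is large, whatever the later choice of $h$ and $R$.

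The second group consists of the terms $t'_{e'e}F_{e'}$ and $\eps_{e'e}P_{e'}$ of $X_e$. They are supported over $O_{e'}\cup S_{e'}$, and a point lies over at most $C$ such sets. By \eqref{low1} and Lemma \ref{Lflux}, they contribute at most
\[
o(1)\,\alpha^{-1}\sup_{e'}\sum_e\exp\big((C-\lambda/C)\,\dd(e,e')\big).
\]
This is $o(1)$ if $\lambda$ was chosen large in terms of the network. We fix $h$.

The third group consists of the $Y_e$. By \eqref{low1} it contributes at most $C_he^{(C-\lambda/2)R}$, which is small for large $R$.
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{Preal}]
Let $U=\Phi u+y$. Over $\cO_i$, only the term $u_iy_i$ depends on $(\sigma_i,\sigma_i')$. So \eqref{eqy} gives
\begin{equation}\label{div1}
\dv A_1\nabla U=L\Phi u-\sum_iu_i\dv P_i.
\end{equation}

Over $S_e$ we have $U=\Phi u+\sum_{e'}u_{e'}v_{e'}\cos\sigma_{e'}$. Also $\partial_{\sigma_e}(\sin\sigma_e\cos\sigma_{e'})=\partial_{\sigma_{e'}}(\cos\sigma_e\sin\sigma_{e'})$, whether or not $e'=e$. Hence the terms with $\partial_\tau v_{e'}$ cancel in $\dv A_2\nabla U$, and
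\begin{equation}\label{div2}
\dv A_2\nabla U=\sum_e\gamma_e\,(\partial_\tau\Phi u)\dv P_e.
\end{equation}

Over $\cO_i'$ we have $\partial_{\sigma_i}U=-u_ik_iv_i\sin(k_i\sigma_i)$. So $A_3\nabla U=\sum u_iX_i^\sharp$, which has the same divergence as $\sum u_iX_i$. By \eqref{rec},
\[
\sum_iu_iX_i=\cF+\sum_e\sum_{j\ge0}u_{e,j}P_{e,j}+\sum_e\sum_{e'\ne e}\eps_{ee'}u_{e'}P_e.
\]
Add the divergence of this field to \eqref{div1} and \eqref{div2}. By \eqref{read} all the terms $\dv P_i$ cancel, and
\[
\dv A\nabla U=\dv(a\nabla\Phi u+\cF).
\]
The right-hand side vanishes by \eqref{flux}, because $u$ is harmonic.

Finally $\Phi u'$ is a function on $Z$. The component of $A\nabla U$ along $Z$, averaged over the other variables, is $a\nabla\Phi u+\cF$. So \eqref{flux} gives $\int A\nabla U\cdot\nabla\Phi u'=\cN(u,u')$.
\end{proof}

\section{Kernels without an extension}\label{Sneg}

We return to $\Omega=\R^n\setminus\R^d$.

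\begin{lemma}\label{Lrank}
Let $A$ be elliptic, and let $I,I'$ be disjoint closed cubes in $\R^d$. There is a constant $C$ with the following property. For each $j\ge1$ there is a subspace of $C_0^\infty(I')$, of codimension at most $Cj^n$, such that
\[
|\cD_A(f,g)|\le C2^{-j}\|f\|_{C^1}\|g\|_{C^1}
\]
for $f$ in this subspace and $g\in C_0^\infty(I)$.
\end{lemma}

\begin{proof}
Let $3r$ be the distance from $I$ to $I'$ in the maximum norm. For $0\le i\le j$, let $U_i$ be the neighborhood of $I$ in $\R^n$ of radius $r(2-i/j)$ for this norm. Cover $U_0$ by a grid of cubes of side $\eps/j$. We require that $u_f$ have zero weighted mean on each of them. These are at most $C(j/\eps)^n$ linear conditions on $f$.

The trace of $u_f$ vanishes in $U_0$. So the Caccioppoli and Poincar\'e inequalities give
\[
\int_{U_{i+1}}|\nabla u_f|^2w\le Cj^2\int_{U_{i+1/2}}u_f^2\,w\le C\eps^2\int_{U_i}|\nabla u_f|^2w.
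\]
Fix $\eps$ so that $C\eps^2\le\frac14$. Then the energy of $u_f$ in $U_j$ is at most $C4^{-j}\|f\|_H^2$. To conclude, compute $\cD_A(f,g)$ with the extension of $g$ obtained by multiplying it by a fixed cut-off in the last $n-d$ variables.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main2}]
Set $\varphi(t)=\inf_jM_jt^{-j}$ for $t>0$. This function is positive and nonincreasing, and $M_j=\sup_tt^j\varphi(t)$ by log-convexity. The function
\[
F(t)=\sum_{i\ge1}i^{-2}\varphi(i)\cos(it)
\]
satisfies $|F^{(j)}|\le2M_j$.

Let $I'=[-2\pi,2\pi]^d$ and $I=I'+10\pi\ee_1$. Let $\eta$ be an even Gevrey function of order $2$, compactly supported in $\R^d\setminus\{0\}$, and equal to $1$ on $I-I'$. For a small $\eps>0$, set
\[
K(x,y)=|x-y|^{-d-2s}+\eps\,\eta(x-y)F(x_1-y_1).
\]
Since $i!^2M_{j-i}\le M_iM_{j-i}\le M_j$, this is a kernel of class $M$.

Suppose that $K$ has an extension in $\R^n$. So does $|x-y|^{-d-2s}$, as we saw in Section \ref{Sset}. Lemma \ref{Lrank} applies to both, hence to their difference. So
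\begin{equation}\label{rk}
\Big|\iint F(x_1-y_1)\,g(x)f(y)\,dx\,dy\Big|\le C2^{-j}\|f\|_{C^1}\|g\|_{C^1}
\end{equation}
for all $f$ in a subspace of $C_0^\infty(I')$ of codimension less than some integer $J\approx j^n$.

Choose $\zeta\in C_0^\infty(I')$ whose translates by $2\pi\mathbb Z^d$ sum to $1$. The subspace contains a function
\[
f(x)=\zeta(x)\sum_{i=1}^Ja_i\cos(ix_1),\qquad\text{with }\sum a_i^2=1.
\]
Let $g=f(\cdot-10\pi\ee_1)$. By orthogonality, the left-hand side of \eqref{rk} is a fixed positive multiple of $\sum i^{-2}\varphi(i)a_i^2$, which is at least $J^{-2}\varphi(J)$. The right-hand side is at most $CJ^32^{-j}$.

So $\varphi(J)\le CJ^52^{-j}$ for every $j$. Since $\varphi$ is nonincreasing and bounded by $1$, it follows that $\varphi(t)\le C\exp(-ct^{1/n})$ for all $t>0$. Therefore $M_j=\sup_tt^j\varphi(t)\le C^jj!^n$.
\end{proof}

\end{document}
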